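\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\emst}{emst}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{invariant}[theorem]{Invariant}

\title{Keeping the Tree in Trim:\\
Euclidean Minimum Spanning Trees in\\
$O(\log^3 n)$ Worst-Case Time per Update}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Euclidean minimum spanning tree (EMST) of $n$ points in the plane can be maintained under insertions and deletions in $O(\log^3 n)$ time per update. The algorithm is deterministic, the bound holds in the worst case, and the model is the real RAM without the floor function. The best previous bound was $O(\log^6 n)$ amortized time, and to our knowledge no polylogarithmic worst-case bound was known. We start from the idea behind the linear-time EMST algorithm of L\"offler and Mulzer~\cite{LM12}: in a fixed direction, a point matters at only a constant number of scales. We use it to maintain a plane supergraph of the EMST that changes by a constant number of edges per update.

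As a corollary, we obtain the same worst-case bound for dynamic bichromatic closest pairs, for which the best previous deletion time was $O(\log^4 n)$ amortized.
\end{abstract}

\section{Introduction}

The Euclidean minimum spanning tree of a planar point set has been computable in optimal $O(n\log n)$ time since 1975~\cite{SH75}. It is also very stable: inserting or deleting a point changes only a constant number of its edges. Finding those edges is much harder. The tree is a subgraph of the Delaunay triangulation, but one update can change a linear number of Delaunay edges, and the edge that reconnects the tree may be far from the deleted point. It is natural to ask whether every single update can nevertheless be handled in polylogarithmic time. We show that it can, deterministically, in time $O(\log^3 n)$.

Sublinear update times go back to Agarwal, Eppstein and Matou\v{s}ek~\cite{AEM92} and to Eppstein~\cite{Epp95}. Eppstein's reduction turns one update into $O(\log^2 n)$ updates of \emph{bichromatic closest pair} problems, whose solutions form the edges of a graph that contains the EMST. Polylogarithmic amortized bounds followed from the minimum spanning forest algorithm of Holm, de Lichtenberg and Thorup~\cite{HLT01} and from Chan's dynamic convex hulls~\cite{Chan10}. After improvements by Kaplan \emph{et al.}~\cite{KMRSS20} and Chan~\cite{Chan20}, a bichromatic closest pair update takes $O(\log^4 n)$ amortized time, and an EMST update takes $O(\log^6 n)$.\footnote{Wang~\cite{Wang26} announced an improvement by almost a logarithmic factor. The arXiv version of that paper reports an error that invalidates its main result.} For general graphs, Meierhans, Probst Gutenberg and Yeh~\cite{MPY26} recently gave a randomized minimum spanning forest algorithm with polylogarithmic worst-case update time. This does not resolve the Euclidean problem, since the geometric structures above are amortized as well.

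Our approach comes from the static setting. L\"offler and Mulzer~\cite{LM12} compute the EMST from a compressed quadtree in linear time. They split the pairs of a well-separated pair decomposition by direction, as Yao~\cite{Yao82} did for edges. They then show that in each direction a point can contribute an EMST edge at only $O(1)$ scales, and that at each scale only $O(1)$ pairs around a square matter. The resulting supergraph is close enough to planar for the tree to be extracted quickly. In dynamic terms, this suggests that an update should touch only $O(1)$ edges of a suitable supergraph.

Three difficulties arise. First, it is open whether an explicit pair decomposition can be maintained in sublinear worst-case time on the real RAM~\cite{dBCHR26}. We replace it by a local condition on edges, and we use only static quadtrees. Second, we want the supergraph to be plane, so that no algorithm for general graphs is needed. Third, we must solve the closest pair problems that arise without amortization. For this we give a sweep that equips most points with a constant number of \emph{guards}, such that every point guards only a constant number of others. A static structure remains correct for a point as long as its guards are present.

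The third part owes much to earlier work. Chan~\cite{Chan10,Chan20} introduced the strategy of passing troublesome points on to a smaller static structure and of reinserting points after a deletion. He used shallow cuttings, which cause $O(\log n)$ reinsertions per structure and deletion; guards cause $O(1)$. Recording pairs between small and large subsets is also the basis of the closest pair structures in~\cite{Epp95,Chan20}. Sweeps for nearest neighbors in a cone are due to Chang, Huang and Tang~\cite{CHT90}. Our schedule of reconstructions adapts the logarithmic method~\cite{BS80} and its worst-case version~\cite{OvL81}.

\subsection{Applications}

Bichromatic closest pairs are the main ingredient of the earlier EMST structures. Here the order is reversed: we get them from the tree, with faster deletions than before and for any number of colors. We can also answer connectivity queries in disk graphs whose common radius is given only with the query.

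\subsection{Organization of this paper}

Section~\ref{sec:prelim} collects the known tools. In Section~\ref{sec:essential} we define the edges that the supergraph must contain and show that an update affects them at only $O(1)$ scales. Section~\ref{sec:guards} describes the sweep, and Section~\ref{sec:dynamic} builds from it a dynamic structure that finds these edges. The main result, Theorem~\ref{thm:main}, is proved in Section~\ref{sec:emst}. Its consequences follow in Section~\ref{sec:applications}.

\section{Preliminaries}\label{sec:prelim}

We call the points of the current set $P$ \emph{sites}. Initially $P$ is empty, and a point that is inserted again counts as a new site. We assume that an upper bound $n$ on $|P|$ is known. Appendix~\ref{app:model} removes this assumption and describes the model of computation.

\subsection{Spanning Trees and Gabriel Graphs}

An \emph{edge} is a pair of sites, and $|f|$ denotes the length of an edge $f$. We assume that all edges have different lengths, so the tree $\emst(P)$ is unique. By the \emph{cycle property}, the longest edge of a cycle is not in $\emst(P)$. The \emph{disk} of an edge is the closed disk that has the edge as a diameter. An edge is a \emph{Gabriel edge} if its disk contains no third site. The Gabriel edges form a plane graph that contains $\emst(P)$~\cite{MS80}.

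We need two dynamic data structures.

\begin{theorem}[Eppstein \emph{et al.}~\cite{EITTWY92}]\label{thm:plane}
Let $G$ be a weighted straight-line graph with at most $n$ vertices that remains plane while edges and isolated vertices are inserted and deleted. The minimum spanning forest of $G$ can be maintained, and its changes reported, in $O(\log n)$ time per operation and $O(n)$ space.\footnote{Each operation consists of $O(1)$ operations on dynamic trees for the primal and the dual forest. With the worst-case version of dynamic trees~\cite{ST83}, the bound holds in the worst case. A search tree at each vertex gives the position of a new edge in the cyclic order.}
\end{theorem}

\begin{theorem}[Willard and Lueker~\cite{WL85}]\label{thm:range}
A set of $O(n)$ points in $\mathbb{R}^3$ can be stored in $O(n\log^2 n)$ space so that an update takes $O(\log^3 n)$ time and the $k$ points in an axis-parallel box can be reported in $O(\log^3 n+k)$ time, both in the worst case.
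\end{theorem}

\subsection{Cones and Neighbors}

Let $\eps=1/25$, and fix an even constant $K$ with $\theta:=2\pi/K\le 1/100$. Divide the plane into closed cones $\Gamma_1,\dots,\Gamma_K$ of opening angle $\theta$ with apex at the origin. Since $K$ is even, each $-\Gamma_i$ is one of these cones. The \emph{$i$-th neighbor} of a point $z$ is the site other than $z$ in $z+\Gamma_i$ that is nearest to $z$, if there is one.

We assume that $P$ is in general position at all times. Besides distinct edge lengths, this means the following. No two sites have the same projection onto the axis of a cone. No three sites are collinear, no four are cocircular, and no third site lies on the boundary of the disk of an edge. Finally, if $z$ is a site or the midpoint of an edge, then no site other than $z$ lies on the boundary of a cone $z+\Gamma_i$, and the sites in that cone have distinct distances from $z$.

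\subsection{Quadtrees}

A \emph{compressed quadtree} for a set $X$ of $m$ sites is a tree with $O(m)$ nodes. Each node $v$ has an axis-parallel square, whose diameter we denote by $|v|$. An inner node has either four children, one for each quadrant, or a single child. In the second case the child's square lies in that of $v$, is at most half as large, and contains all sites of $v$. A leaf holds at most one site. We attach each site to its leaf as an additional child of diameter $0$.

\begin{theorem}[L\"offler and Mulzer~\cite{LM12}]\label{thm:qt}
A compressed quadtree for $X$ can be computed from the Delaunay triangulation of $X$ in $O(m)$ time without the floor function. Hence it can be computed from $X$ in $O(m\log m)$ time.
\end{theorem}

For $q\in X$ and $s>0$, let $v(q,s)$ be the highest ancestor of $q$, possibly $q$ itself, of diameter at most $s$.

\begin{lem}\label{lem:qt}
After $O(m\log m)$ preprocessing, each of the following takes $O(\log m)$ time:
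(i) given $q$ and $s$, find $v(q,s)$;
(ii) given $s$ and a disk of radius $O(s)$, find $O(1)$ nodes that include $v(q,s)$ for all $q\in X$ in the disk.
\end{lem}

\begin{proof}
Compute a centroid decomposition of the tree. Suppose that a property of nodes can be tested in constant time and holds exactly on a path that starts at the root. A test at $v$ tells us whether the last node of the path lies in the subtree of $v$, so we can find that node in $O(\log m)$ steps. For (i), use the property that $v$ is an ancestor of $q$ and $|v|>s$.

For (ii), take the $O(1)$ points of a grid of spacing $s/2$ that lie within distance $s$ of the disk. For each such point $z$, find the last node $u$ with $|u|>s$ that has $z$ in the interior of its square. Report the children of these nodes and the root. If $v(q,s)$ is not the root, then the square of its parent $u$ contains $q$ and has side length more than $s/2$. Thus one of the grid points lies in its interior. All children of $u$ have the same diameter, which is at most $s$, so the search for that grid point ends at $u$.
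\end{proof}

\section{Essential Edges}\label{sec:essential}

Let $f=pq$ be an edge. Choose coordinates $(\sigma,\tau)$ in which $p=(0,0)$ and $q=(1,0)$, and define the triangle
\[
A_f:=\bigl\{(\sigma,\tau)\;:\;\sigma<\tfrac12,\ |\tau|\le\tfrac12\bigl(\sigma+\tfrac1{10}\bigr)\bigr\}.
\]
Let $B_f$ be its mirror image in the line $\sigma=1/2$. We call $f$ \emph{essential} if it is a Gabriel edge and no shorter edge joins a site in $A_f$ to a site in $B_f$. The pair $A_f,B_f$ takes the place of the well-separated pair of $f$.

Two edges are \emph{similar} if their endpoints can be matched so that matched endpoints have distance at most $\eps$ times the length of the longer edge.

\begin{observation}\label{obs:essential}
(i) Every edge of $\emst(P)$ is essential.
(ii) An essential edge is not similar to a shorter edge.
(iii) If $pq$ is essential and $q\in p+\Gamma_i$, then $q$ is the $i$-th neighbor of $p$.
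\end{observation}

\begin{proof}
Let $f=pq$ and $|f|=1$. Every point of $A_f$ has distance less than $1$ from $p$, and every point of $B_f$ has distance less than $1$ from $q$. A shorter edge between $A_f$ and $B_f$ would thus make $f$ the longest edge of a cycle. This proves (i).

The distance from $p$ to the boundary of $A_f$ is $1/\sqrt{500}>\eps$, and likewise for $q$ and $B_f$. This proves (ii).

For (iii), suppose that a site $x\ne p$ in $p+\Gamma_i$ has $|px|<1$. It lies outside the disk of $f$, so $|px|\ge\cos\theta$. Then $|xq|\le\theta+1-\cos\theta\le\eps$. Hence $px$ is a shorter edge similar to $f$, which contradicts (ii).
\end{proof}

For a point $w$ and $r>0$, an edge $f$ is \emph{near} $(w,r)$ if $r\le|f|\le4r$ and both endpoints of $f$ have distance at most $8r$ from $w$. The next lemma is the dynamic counterpart of the fact from~\cite{LM12} that a point matters at $O(1)$ scales per direction.

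\begin{lem}\label{lem:scales}
Let $Q$ be a set of sites and $w\notin Q$. Let $r_i$ be the distance from $w$ to its $i$-th neighbor in $Q$, whenever that neighbor exists. Let $f$ be an edge on $Q\cup\{w\}$ such that
\begin{enumerate}
\item[(a)] the disk of $f$ contains $w$, possibly as an endpoint, and contains no site of $Q$ other than endpoints of $f$; or
\item[(b)] $f$ is essential for $Q$ but not for $Q\cup\{w\}$.
\end{enumerate}
Then $f$ is near $(w,r_i)$ for some $i$.
\end{lem}

\begin{proof}
Let $f=pq$ and $|f|=1$. In both cases $w$ has distance at most $2$ from $p$ and from $q$. It therefore suffices to find an $i$ with $1/4\le r_i\le1$.

(a) Assume $|wp|\le|wq|$. Then $|wp|\le1/\sqrt2$ and $1/2\le|wq|\le1$. Choose $i$ with $q\in w+\Gamma_i$, so $r_i\le1$. The midpoint of $wq$ has distance $|wp|/2<0.36$ from the center of the disk. Every point of $w+\Gamma_i$ at distance $|wq|/2$ from $w$ is within $\theta/2$ of this midpoint, so it lies in the interior of the disk. By convexity, so does every point of the cone other than $w$ that is closer to $w$. The interior contains no site of $Q$, so $r_i\ge|wq|/2\ge1/4$.

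(b) If $w$ lies in the disk of $f$, then (a) applies. Otherwise we may assume by symmetry that $w\in A_f$ and that $|wq'|<1$ for a site $q'\in Q\cap B_f$. Neither $w$ nor $q'$ lies in the interior of the disk.

A point $(\sigma,\tau)\in A_f$ with $\sigma>0$ outside the interior of the disk satisfies
\[
\sigma/2\le\sigma(1-\sigma)\le\tau^2\le(\sigma+0.1)^2/4 .
\]
This fails for $0.01\le\sigma\le0.5$. Hence $w$ has $\sigma<0.01$ and $|\tau|\le0.055$, and the symmetric bounds hold for $q'$. The segment $wq'$ therefore has slope less than $1/8$ in absolute value.

Choose $i$ with $q'\in w+\Gamma_i$, and let $x$ be the $i$-th neighbor of $w$. Then $r_i\le|wq'|<1$. The vector $x-w$ points to the right and has slope less than $1/2$ in absolute value. If $r_i<1/4$, it follows that $x\in A_f$. Moreover $|xq'|<|wq'|<1$, since $|wx|\le|wq'|$ and the angle at $w$ is at most $\theta$. Then $f$ is not essential for $Q$, a contradiction.
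\end{proof}

\section{From a Point Set to Guards}\label{sec:guards}

We now describe the static structure. Fix a cone $\Gamma_i$ and write $C(h):=h-\Gamma_i$, so that $z\in C(h)$ if and only if $h\in z+\Gamma_i$. A site $g\neq h$ \emph{blocks} $h$ at a point $z\ne g$ if $z\in C(g)$ and $|gz|\le|hz|$. The goal of this section is the following theorem.

\begin{theorem}\label{thm:guards}
Let $X$ be a set of $m$ sites. In $O(m\log m)$ time and space we can divide $X$ into \emph{accepted} and \emph{rejected} sites, assign to each accepted site $h$ a set of \emph{guards} in $X\setminus\{h\}$, and build a search structure, such that:
\begin{enumerate}
\item[(i)] at most $m/4$ sites are rejected;
\item[(ii)] every site is a guard of $O(1)$ accepted sites;
\item[(iii)] a search for a point $z$ and a cone $\Gamma_i$ takes $O(\log m)$ time and returns at most one accepted site. If $h$ is accepted, $z$ lies in the interior of $C(h)$, and no guard of $h$ blocks $h$ at $z$, then the search returns $h$.
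\end{enumerate}
\end{theorem}

We perform one sweep for each cone. A site is accepted if no sweep rejects it, and its guards are those from all $K$ sweeps. Consider one cone, and rotate the plane so that the cones $C(h)$ open upward, symmetrically about the vertical. Let $h=(x_h,y_h)$. At height $y\ge y_h$, the cone $C(h)$ occupies an interval $[\lambda_h(y),\rho_h(y)]$.

\subsection{The Sweep}

\paragraph{Pieces and walls.}
A \emph{wall} is a continuous piecewise linear function $x=\omega(y)$ of constant complexity. A \emph{piece} belongs to a site and carries a set of left walls and a set of right walls. Its \emph{section} at height $y$ is the open interval from the largest left wall to the smallest right wall. The first piece of $h$ has the left wall $\lambda_h$ and the right wall $\rho_h$. As an exception, its section at height $y_h$ is the single point $h$. We move a horizontal line upward and keep a list of pieces, ordered from left to right.

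\paragraph{Separating two pieces.}
Let $A$ and $B$ be consecutive pieces that belong to different sites $a$ and $b$. To \emph{separate} them, we make $a$ and $b$ guards of each other and add walls as follows.
\begin{itemize}
\item \emph{Nested cones}, say $b\in C(a)$. If $A$ precedes $B$, then $A$ receives the right wall $\lambda_b$. Otherwise $A$ receives the left wall $\rho_b$.
\item \emph{Non-nested cones}, say $x_a<x_b$. Let $\beta(y)$ be the $x$-coordinate of the bisector of $a$ and $b$ at height $y$, and put
\[
\mu(y):=\operatorname{median}\{\beta(y),\rho_a(y),\lambda_b(y)\}.
\]
Then $A$ receives $\mu$ as a right wall and $B$ receives $\mu$ as a left wall. We do this regardless of their order in the list.
\end{itemize}

\paragraph{Events.}
Let $\Delta:=32K$. The line stops when a section becomes empty and when it reaches a site. At each stop we \emph{repair} the list, by applying the first applicable rule below until none applies.
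\begin{enumerate}
\item If a site that is not yet rejected has taken part in at least $\Delta$ separations in this sweep, reject it and remove all its pieces.
\item If a piece has an empty section, remove it.
\item If two consecutive pieces of different sites have not been separated, separate them.
\end{enumerate}
When the line reaches a site $g$, we first repair the list and then insert the first piece of $g$ at its position. By general position, $g$ lies on no wall of an earlier piece. If $g$ lies in the section of a piece $A$, we \emph{split} $A$. That is, we replace $A$ by two copies, put the new piece between them, and at once separate it from both; the cones are nested in this case. The copies inherit the walls of $A$ and remain separated from their outer neighbors. Finally, we repair the list again.

Note that no piece ever expands into the space left by another one. This is what keeps the cost of a rejection constant.

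\subsection{Analysis}

\begin{claim}\label{clm:order}
After each repair and until the next stop, the sections are nonempty, disjoint, and ordered as in the list.
\end{claim}

\begin{proof}
By continuity, the nonempty sections are still disjoint and ordered when the line arrives at a stop. At that height we only shrink sections, remove them, or insert a point at its proper position, and this preserves the order.

The section of a new site $g$ is not cut at height $y_g$. A nested separation adds no wall to its piece. In a non-nested separation from a site $a$ with $x_a<x_g$, both $\beta(y_g)$ and $\rho_a(y_g)$ are less than $x_g$, so $\mu(y_g)<x_g$. The case $x_a>x_g$ is symmetric. Hence, after the repair, all sections stay nonempty for some time.

It remains to see that two consecutive pieces keep their order. Suppose first that they belong to different sites. Then they have been separated, and they share a wall that is a right wall of one and a left wall of the other. Both sections are nonempty, so the first piece in the list is the one to the left of this wall. Now suppose that they belong to the same site. Then they descend from the two copies in a split caused by some site $g$. The first has the right wall $\lambda_g$, and the second has the left wall $\rho_g\ge\lambda_g$.
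\end{proof}

\begin{claim}\label{clm:count}
The sweep rejects at most $m/(4K)$ sites, and every site takes part in at most $\Delta+1$ separations.
\end{claim}

\begin{proof}
Each site lengthens the list by at most two, so there are at most $2m$ removals. A site creates at most two pairs that need to be separated, and a removal creates at most one. There are thus at most $4m$ separations, and at most $8m/\Delta=m/(4K)$ sites take part in $\Delta$ of them. Rule~1 is checked before each further separation, except that a split performs two at once.
\end{proof}

\begin{claim}\label{clm:track}
Let $h$ be accepted, and let $z$ be a point in the interior of $C(h)$ at which no guard blocks $h$. Consider the list after all stops strictly below $z$. It contains a piece of $h$ whose section at the height of $z$ contains $z$.
\end{claim}

\begin{proof}
Only guards that lie strictly below $z$ have been used so far. For such a guard $g$, no point $z'$ of the segment $hz$ satisfies
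\begin{equation}\label{eq:block}
z'\in C(g)\quad\text{and}\quad|gz'|\le|hz'|.
\end{equation}
Otherwise $z\in C(g)$ and $|gz|\le|gz'|+|z'z|\le|hz|$, so $g$ would block $h$ at $z$.

We follow the segment upward, starting in the first piece of $h$. It stays strictly between $\lambda_h$ and $\rho_h$. We show that whenever the piece containing it receives a wall, the rest of the segment lies strictly on the permitted side.

Suppose that the wall is $\mu$, from a non-nested separation with a site $g$. By symmetry, let $x_h<x_g$, so that $\rho_h<\rho_g$. Assume that a point of the segment has $x$-coordinate $x\ge\mu$. At least two of $\beta,\rho_h,\lambda_g$ are then at most $x$. Since $x<\rho_h$, we get $\beta\le x$ and $\lambda_g\le x<\rho_g$. This point satisfies~\eqref{eq:block}, a contradiction.

Suppose next that the wall comes from a nested separation, so $g\in C(h)$. For every $z'\in C(g)$, the vectors $g-h$ and $z'-g$ form an angle of at most $\theta$, so $|gz'|\le|hz'|$. The segment therefore avoids $C(g)$. If the piece precedes that of $g$, then the current point of the segment lies to the left of $\rho_g$, and hence to the left of $\lambda_g$. By continuity it stays there. The other order is symmetric. In a split, we continue in the copy that contains the current point.

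The piece that we follow never has an empty section, and $h$ is never rejected. So the piece is not removed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:guards}]
Properties (i) and (ii) follow from Claim~\ref{clm:count}. By the same claim, a piece has $O(1)$ walls and a sweep makes $O(m)$ changes to the list. We keep the heights at which the sections become empty in a priority queue, and we keep the list in a partially persistent balanced search tree~\cite{DSST89}. The total time and space are $O(m\log m)$.

To search for $z$, we find the version of the list after all stops strictly below $z$. By Claim~\ref{clm:order} and continuity, the endpoints of its sections at the height of $z$ form a nondecreasing sequence. A binary search thus finds the section that contains $z$, if there is one. We return its site if that site is accepted. Property (iii) follows from Claim~\ref{clm:track}.
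\end{proof}

\section{From Guards to Essential Edges}\label{sec:dynamic}

We next make the structure dynamic and use it to find essential edges. We first describe a single building block, and then a schedule that keeps $O(\log n)$ blocks up to date.

\subsection{Blocks}

A \emph{block} with \emph{input} $X$ consists of the structure of Theorem~\ref{thm:guards} and a compressed quadtree for the accepted sites, preprocessed as in Lemma~\ref{lem:qt}. Both are static. The block \emph{covers} a site $q\in P$ if $q$ is accepted and all its guards are still in $P$.

The block also stores a changing set of \emph{links}. A link is a pair $(p,q)$ in which $q$ is accepted and $p$ is any site, not necessarily in $X$. For every accepted $q$ and every cone $\Gamma_i$, a priority queue $H(q,i)$ holds links $(p,q)$ with $q\in p+\Gamma_i$, ordered by length. For every quadtree node $v$ and every cone, there is a search tree $T(v,i)$, also ordered by length. As long as $q$ has not been deleted, the shortest link $(p,q)$ of $H(q,i)$ is stored in
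\[
T\bigl(v(q,\eps|pq|/2),\,i\bigr).
\]
These trees contain no other links. There are two update operations.
\begin{itemize}
\item To \emph{register} a site $p$ that is not yet registered, search for $p$ and each cone $\Gamma_i$. If the search returns an undeleted site $q\ne p$ in $p+\Gamma_i$, add $(p,q)$ to $H(q,i)$.
\item To \emph{delete} a site $g$, remove the at most $K$ links of the form $(g,q)$. If $g$ is accepted, mark it as deleted and remove the shortest links of the queues $H(g,i)$ from the trees.
\end{itemize}
A dictionary locates the records of a site in the block. Each operation changes the minimum of $O(1)$ queues, so by Lemma~\ref{lem:qt}(i) it takes $O(\log n)$ time. Once all deletions have been reported to the block, every link in the trees is an edge on $P$.

\begin{lem}\label{lem:block}
Given $w$ and $r$, a block can report $O(1)$ edges in $O(\log n)$ time, with the following guarantee. If $f=pq$ is essential and near $(w,r)$, the site $p$ is registered, and the block covers $q$, then $f$ is reported.
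\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:qt}(ii) to the disk of radius $8r$ around $w$, for each $s\in\{\eps r/2,\eps r,2\eps r\}$. For each node $v$ found, each cone $\Gamma_i$, and each threshold $t=r(1+\theta)^j\le4r$ with $j\ge0$, report the shortest link of length at least $t$ in $T(v,i)$. These are $O(1)$ searches.

Let $f$ be as in the statement, with $q\in p+\Gamma_i$. By Observation~\ref{obs:essential}(iii), $q$ is the $i$-th neighbor of $p$. All guards of $q$ are in $P$, so none of them blocks $q$ at $p$. The outcome of a search depends only on static data. Hence the search returned $q$ when $p$ was registered, and $(p,q)$ is in $H(q,i)$. The same observation shows that $p$ is the neighbor of $q$ in the opposite cone. So $(p,q)$ is the shortest link in $H(q,i)$, and it is stored in $T(v,i)$ for $v=v(q,\eps|f|/2)$.

We have $\eps r/2\le\eps|f|/2\le2\eps r$, and diameters at least double from a node to its parent. Thus $v=v(q,s)$ for one of the three values of $s$, and $v$ is examined. Let $t$ be the largest threshold with $t\le|f|$. The link $(p',q')$ reported for $v$, $i$ and $t$ has length in $[t,|f|]$, and $|qq'|\le|v|\le\eps|f|/2$. The vectors $q-p$ and $q'-p'$ both lie in $\Gamma_i$, and their lengths differ by at most $\theta|f|$. Hence
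\[
|pp'|\le(\eps/2+2\theta)|f|\le\eps|f|.
\]
So $p'q'$ is similar to $f$. By Observation~\ref{obs:essential}(ii) it is not shorter than $f$, and therefore it equals $f$.
\end{proof}

\subsection{The Schedule}

Let $L:=\lceil\log_2n\rceil$. We measure time by the number of updates. For every \emph{level} $i\in\{0,\dots,L\}$ and every multiple $t$ of $2^i$, there is a block $D(i,t)$ with \emph{start time} $t$. It is prepared during the updates $t+1,\dots,t+2^i$, it is \emph{ready} afterwards, and it is discarded at time $t+2^{i+2}$. Thus $O(L)$ blocks exist at any time. Blocks with $t\le0$ are empty and need no work.

For $i<L$, the \emph{parent} of $D(i,t)$ is the latest block of level $i+1$ that is ready at time $t$. Its start time $t'$ satisfies $2^{i+1}\le t-t'<2^{i+2}$.

\paragraph{Announcements.}
Each update \emph{announces} some sites. An insertion announces the new site. The deletion of $g$ announces every site of $P$ that has $g$ as a guard in a block that was ready before this update. By Theorem~\ref{thm:guards}(ii), an update makes $O(L)$ announcements. We keep a log of the updates and their announcements.

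\paragraph{Inputs.}
The \emph{remainder} of $D(i,t)$ consists of its rejected sites and of the accepted sites that lose a guard in the updates $t+1,\dots,t+2^i$. The input of $D(L,t)$ is the set of all sites present at time $t$. For $i<L$, let $t'$ be the start time of the parent of $D(i,t)$. The input of $D(i,t)$ consists of the sites present at time $t$ that are in the remainder of the parent or were announced during $(t',t]$.

\paragraph{Preparation.}
In the first half of its preparation period, a block assembles its input, builds its static part, and registers all sites of the input. At level $L$, the input is assembled from the previous input and the log. In the second half, the block replays the logged updates since its start time, two per current update. It deletes each deleted site, registers each announced site, and collects its remainder. At level $0$, both halves take place in a single update. A ready block receives each deletion and each announcement immediately.

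\begin{lem}\label{lem:time}
The schedule takes $O(\log^3n)$ time per update in the worst case, and $O(n\log^2n)$ space. The input of a block of level $i$ has size $O(2^iL)$.
\end{lem}

\begin{proof}
Let $m_i$ be the largest input size at level $i$, so $m_L\le2^L$. By Theorem~\ref{thm:guards}, a remainder at level $i+1$ has size at most $m_{i+1}/4+O(2^i)$. There are $O(2^iL)$ announcements during $(t',t]$. Thus $m_i\le m_{i+1}/4+c2^iL$ for a constant $c\ge1$, and downward induction gives $m_i\le2c2^iL$.

The first half of a preparation at level $i$ therefore takes $O(2^iL\log n)$ time, which we spread evenly over its updates. Processing one update with its announcements costs a block $O(L\log n)$ time, whether it is replayed or not. Each of the $O(L)$ blocks thus needs $O(L\log n)$ time per update.

A block uses $O(n\log n)$ space, and only the last $O(n)$ updates are needed in the log. Discarded data is released gradually, within the same time bound.
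\end{proof}

\subsection{Answering Queries}

Let $t^*$ be the current time. Put $D_0:=D(0,t^*-1)$, let $D_{i+1}$ be the parent of $D_i$, and let $t_i$ be the start time of $D_i$. By induction, $t^*-t_i<2^{i+2}$. So all of $D_0,\dots,D_L$ exist and are ready. The \emph{buffer} consists of the sites of $P$ that are in the remainder of $D_0$ or were announced in the last update. It has size $O(L)$. The \emph{rank} of a site is the largest $i$ such that $D_i$ covers it, or $-1$ if there is no such $i$.

\begin{claim}\label{clm:rank}
A site $p\in P$ of rank $i$ is registered in $D_j$ for every $j\ge\max\{i,0\}$. If $i=-1$, then $p$ is in the buffer.
\end{claim}

\begin{proof}
We show by downward induction that, for all these $j$, the site $p$ is in the input of $D_j$ or was announced after $t_j$. In both cases it is registered in $D_j$. For $j=L$, the site was either present at time $t_L$ or inserted later.

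Suppose that the statement holds for some $j>i$, so $D_j$ does not cover $p$. If $p$ is in the input of $D_j$, then it was rejected or has lost a guard. A guard that is lost during the preparation puts $p$ into the remainder, and one that is lost later causes $p$ to be announced. In every case, $p$ is in the remainder of $D_j$ or was announced after $t_j$. If $j\ge1$, it follows that $p$ is in the input of $D_{j-1}$ or was announced after $t_{j-1}$. If $j=0$, it follows that $p$ is in the buffer.
\end{proof}

\begin{theorem}\label{thm:oracle}
We can maintain $P$ in $O(\log^3n)$ worst-case time per update and $O(n\log^2n)$ space so that each of the following queries takes $O(\log^2n)$ time:
\begin{enumerate}
\item[(i)] find the $K$ neighbors of a site, or of the site that has just been deleted;
\item[(ii)] decide whether a given edge is a Gabriel edge;
\item[(iii)] given $w$ and $r$, report $O(1)$ edges that include all essential edges near $(w,r)$.
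\end{enumerate}
\end{theorem}

\begin{proof}
The update time and space are given by Lemma~\ref{lem:time}.

To find the $i$-th neighbor of a point $z$, we search in $D_0,\dots,D_L$ and scan the buffer. Among the sites found, we take the nearest one that is in $P$, differs from $z$, and lies in $z+\Gamma_i$. By Claim~\ref{clm:rank}, the true neighbor $h$ is in the buffer or is covered by some $D_j$. In the second case its guards are in $P$. By general position none of them blocks $h$ at $z$, so the search in $D_j$ returns $h$. This proves (i). For (ii), we find the neighbors of the midpoint of the edge in the same way, and we check whether one of them lies in the interior of the disk.

For (iii), we collect the edges that Lemma~\ref{lem:block} reports for $D_0,\dots,D_L$, and all $O(L^2)$ edges between buffer sites. Let $pq$ be essential and near $(w,r)$, where the rank $j$ of $q$ is at least that of $p$. If $j=-1$, both endpoints are in the buffer. Otherwise $D_j$ covers $q$, and $p$ is registered in $D_j$ by Claim~\ref{clm:rank}. So $pq$ is collected.

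Now we drop the edges that are not near $(w,r)$. We cover the disk of radius $8r$ around $w$ by a grid of $O(1)$ cells of diameter at most $\eps r$. For each pair of cells, we keep only the shortest edge between them. Two edges between the same cells are similar, so by Observation~\ref{obs:essential}(ii) no essential edge is lost.
\end{proof}

\section{From Essential Edges to the Spanning Tree}\label{sec:emst}

It remains to maintain the supergraph $G$. It need not consist of exactly the essential edges. The following is enough.

\begin{invariant}\label{inv}
(I) Every edge of $G$ is a Gabriel edge. (II) Every essential edge is in $G$. (III) No two edges of $G$ are similar.
\end{invariant}

By (I), the graph $G$ is plane. By (II) and Observation~\ref{obs:essential}(i), its minimum spanning tree is $\emst(P)$. We store $G$ in the structure of Theorem~\ref{thm:plane}. We also represent each edge by its midpoint and its length, and we store these points of $\mathbb{R}^3$ in the structure of Theorem~\ref{thm:range}.

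\begin{observation}\label{obs:packing}
Suppose that (III) holds. In $O(\log^3n)$ time we can list the edges of $G$ that are near a given pair $(w,r)$, or those that are similar to a given edge. In both cases there are $O(1)$ of them.
\end{observation}

\begin{proof}
In both cases there is an $r'$ such that the edges in question have length in $[r'/2,4r']$ and midpoint in a known square of side $O(r')$. This is a box query. The endpoints of all edges in the box lie in a square of side $O(r')$, which we divide into $O(1)$ cells of diameter at most $\eps r'/2$. By (III), at most one of these edges joins any given pair of cells.
\end{proof}

\paragraph{The update algorithm.}
When a site $w$ is inserted or deleted, we proceed as follows.
\begin{enumerate}
\item Update the structure of Theorem~\ref{thm:oracle}, and find the distances $r_i$ from $w$ to its neighbors. If $w$ is new, add it to $G$ as an isolated vertex.
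\item For each $r_i$, list the edges of $G$ near $(w,r_i)$. Remove those that are no longer Gabriel edges or that have lost an endpoint. If $w$ was deleted, remove it from $G$.
\item For each $r_i$, ask query (iii) of Theorem~\ref{thm:oracle} for $(w,r_i)$. For each reported Gabriel edge $e$ that is not in $G$, list the edges of $G$ similar to $e$. If one of them is shorter than $e$, do nothing. Otherwise remove all of them and insert $e$.
\end{enumerate}

\begin{lem}\label{lem:update}
The algorithm maintains Invariant~\ref{inv}. It changes $O(1)$ edges of $G$, and $G$ is plane throughout.
\end{lem}

\begin{proof}
Let $Q$ be the set of sites other than $w$. The distances $r_i$ are then those of Lemma~\ref{lem:scales}.

An edge of $G$ can violate (I) after the update only if $w$ is inserted into its disk or is a deleted endpoint. In both cases Lemma~\ref{lem:scales}(a) applies, so the edge is removed in Step~2. Step~3 inserts only Gabriel edges of the new set. Hence (I) is restored and $G$ stays plane. Step~3 preserves (III) by construction.

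For (II), let $f$ be essential after the update. By Observation~\ref{obs:essential}(ii), Step~3 neither removes $f$ nor refuses it, and Step~2 does not remove it either. If $f$ was essential before the update, it therefore stays in $G$. Otherwise there are two cases. If $w$ was inserted, then $w$ is an endpoint of $f$, because an additional site cannot make an old edge essential; so Lemma~\ref{lem:scales}(a) applies. If $w$ was deleted, then Lemma~\ref{lem:scales}(b) applies. In both cases $f$ is near some $(w,r_i)$. It is thus reported in Step~3, and it is in $G$ afterwards.

There are at most $K$ distances $r_i$. By Theorem~\ref{thm:oracle} and Observation~\ref{obs:packing}, each of them causes $O(1)$ changes.
\end{proof}

\paragraph{The main result.}
We can now state our theorem.

\begin{theorem}\label{thm:main}
Let $P$ be a set of at most $n$ points in general position in the plane, subject to insertions and deletions. There is a deterministic data structure of size $O(n\log^2n)$ that maintains $\emst(P)$, and reports the edges that enter and leave it, in $O(\log^3n)$ worst-case time per update on a real RAM without the floor function.
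\end{theorem}

\begin{proof}
By Lemma~\ref{lem:update}, the tree maintained by Theorem~\ref{thm:plane} is $\emst(P)$ after every update. An update consists of one update and $O(1)$ queries in the structure of Theorem~\ref{thm:oracle}, and of $O(1)$ operations on the structures of Theorems~\ref{thm:plane} and~\ref{thm:range}. Each of these takes $O(\log^3n)$ time in the worst case.
\end{proof}

\section{Applications}\label{sec:applications}

For two colors, Chan~\cite{Chan20} maintains the bichromatic closest pair in $O(\log^2n)$ amortized time per insertion and $O(\log^4n)$ per deletion. Our insertions are slower than his, but the bound for a general update is better and holds in the worst case.

\begin{cor}
Let $P$ be a set of at most $n$ points in general position in the plane, colored with any number of colors. The closest pair of points with different colors can be maintained under insertions and deletions in $O(\log^3n)$ deterministic worst-case time per update.
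\end{cor}

\begin{proof}
Let $pq$ be that pair. It is the shortest edge between the color class of $p$ and the rest of $P$, so it belongs to $\emst(P)$. We keep the edges of $\emst(P)$ with differently colored endpoints in a priority queue. An update changes $O(1)$ of them.
\end{proof}

For $d>0$, let $U_d$ be the graph that joins two sites if their distance is at most $d$. Its components are the single-linkage clusters of $P$ at threshold $d$.

\begin{cor}
With the same update time, we can answer the following queries in $O(\log n)$ time: given two sites, find the smallest $d$ for which they are connected in $U_d$; and given $d$, count the components of $U_d$.
\end{cor}

\begin{proof}
The components of $U_d$ are those of the forest formed by the edges of $\emst(P)$ of length at most $d$. The first query therefore asks for the longest edge on a tree path, which a dynamic tree~\cite{ST83} provides. For the second query we count the tree edges longer than $d$ in a balanced search tree.
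\end{proof}

\section{Conclusions}

The planar EMST can be maintained deterministically in polylogarithmic worst-case time, with half the exponent of the previous amortized bound. We have not shown that $O(\log^3n)$ is optimal; sorting gives a lower bound of only $\Omega(\log n)$. The main cost lies in Section~\ref{sec:dynamic}, where a deletion announces $O(\log n)$ sites and each of them is registered in $O(\log n)$ blocks, at logarithmic cost. Can one of these three factors be avoided? Our sweep also relies on the fact that a piece has only two neighbors on the sweep line, and we do not know a substitute for it in three dimensions.

\small
\normalsize

\appendix
\section{The Model and the Size Bound}\label{app:model}

\paragraph{The real RAM.}
We allow arithmetic, square roots and comparisons on real numbers at unit cost, and we treat the directions of the cones as constants. Real numbers are never rounded. The only grids in the algorithm have a constant number of cells, so a point can be located in them by comparisons.

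\paragraph{An unknown number of sites.}
The bound $n$ is used only to choose the number of levels, and it can be removed by global rebuilding~\cite{Ove83}. Whenever $|P|$ has changed by a constant factor, we start a second copy of the structure with a suitable new bound. With each update we insert a constant number of the old sites into the copy, and we apply the update to both copies. We switch when the copy has caught up. At that moment both copies hold the same tree, so the reported changes remain consistent. Theorem~\ref{thm:main} therefore holds with $n$ equal to the current number of sites.

\end{document}
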